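\documentclass[12pt, leqno]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}
\DeclareMathOperator{\Bis}{Bis}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\dad}{dad}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Non AF groupoids for AF algebras not of type I]{Non AF groupoids for every AF $C^*$-algebra that is not type I}
\author{Claude}
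\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a separable AF algebra that is not type I. We prove that every amenable ample groupoid is a restriction of an ample groupoid whose $C^*$-algebra is $A$, with no new isotropy groups. In particular, the isotropy groups of Cartan subalgebras of $A$ are exactly the countable amenable groups. We also prove a dichotomy: up to conjugacy, a separable AF algebra has exactly one $C^*$-diagonal with totally disconnected spectrum if it is type I, and continuum many otherwise.
\end{abstract}

\maketitle

\section{Introduction}

An approximately finite dimensional (AF) $C^*$-algebra is the $C^*$-algebra of an AF groupoid, which is unique up to isomorphism. The unit space of this groupoid gives the standard diagonal subalgebra. By the theory of Kumjian and Renault (\cite{kum}, \cite{ren3}), the Cartan subalgebras with totally disconnected spectrum correspond to presentations of the algebra by topologically principal ample groupoids, possibly with a twist. It is natural to ask which AF algebras have presentations other than the standard one, and how far from AF the groupoids can be.

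The known answers concern particular algebras. Blackadar found diagonals with one dimensional spectrum in the CAR algebra (\cite{bla90}). Evans and Sims gave a non principal ample groupoid whose algebra resembles the CAR algebra (\cite{evanssims}). Mitscher and Spielberg proved that each Effros Shen algebra is the $C^*$-algebra of an ample groupoid with infinite cyclic isotropy at some points (\cite[Theorem 7.2]{ms}). The discussion of Problems XLVII and XLVIII in \cite{stw} raises the questions of how widely this phenomenon extends, and of how to find a non AF diagonal with Cantor spectrum. Kopsacheilis and Winter answered the second question in the CAR algebra, where they found one such diagonal of each positive diagonal dimension (\cite{kw}). They also observed that the example of Evans and Sims becomes the CAR algebra after tensoring with it.

In this paper we determine the full range of both phenomena. Let $A$ be any separable AF algebra that is not type I; it need not be simple or unital. Let $H$ be any amenable ample groupoid. We construct an ample groupoid $G$, with the same unit space as the standard groupoid of $A$, such that $C^*(G) \cong A$, such that $H$ is a restriction of $G$, and such that every nontrivial isotropy group of $G$ is isomorphic to one of $H$ (Theorem \ref{main theorem}). Neither hypothesis can be weakened. The theorem of \cite{ms} on the existence of non principal models is recovered by taking $H = \IZ$ and $A$ an Effros Shen algebra.

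It follows that every countable amenable group is an isotropy group of a Cartan subalgebra of $A$ that is isomorphic to the standard diagonal. When $H$ is principal we obtain diagonals, and we show that $A$ has continuum many pairwise nonconjugate ones of each dynamic asymptotic dimension $1,2,\ldots,\infty$ (Theorem \ref{thm many}). In a type I AF algebra, on the other hand, every diagonal with totally disconnected spectrum is standard, and infinite cyclic isotropy cannot occur (Theorem \ref{thm dichotomy}).

The main theorem is a groupoid counterpart of results of Glimm, Blackadar and Kirchberg on subquotients of algebras that are not type I (\cite{glimm}, \cite{bla85}, \cite{kir}). Matui has recently realized every AF groupoid with compact unit space as a restriction of any minimal effective ample groupoid on the Cantor set (\cite{matui}); here it is the restriction that is arbitrary, and the algebra that is AF. Several parts of our construction adapt known ideas. Coupling the shift with a minimal homeomorphism to remove isotropy is the technique of \cite{sw} and \cite{evsib} (see also \cite{bcss}). The inductive limits with point evaluations follow Goodearl and Dadarlat (\cite{good}, \cite{dad}), in the groupoid form of \cite{barli}. Enlarging an AF groupoid along a small closed set is the setting of the absorption theorem of \cite{gmps}. As in \cite{ms} and \cite{kw} we use the classification of simple nuclear $C^*$-algebras, but we need it only to recognize the universal UHF algebra.

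The paper is arranged as follows. Section \ref{section background} collects the facts that we use. In section \ref{section examples} we place $H$ inside a groupoid $L$ whose finite orbits are dense, and in section \ref{section K-theory} we show that these orbits detect the rational $K$-theory of $C^*(L)$. In section \ref{section UHF} we place $L$ inside a groupoid $J$ for the universal UHF algebra. In section \ref{section enlarging} we attach $J$ to the standard groupoid of $A$, and in section \ref{section identifying} we prove that this does not change the algebra. Section \ref{section counting} distinguishes the resulting diagonals, and section \ref{section type I} treats type I algebras.

\section{Background on ample groupoids}
\label{section background}

All groupoids are second countable, locally compact and Hausdorff, and all $C^*$-algebras are separable. An \'etale groupoid $G$ is \textit{ample} if $G^{(0)}$ is totally disconnected. We write $\Bis(G)$ for the inverse semigroup of compact open bisections, and $G_x = s^{-1}(x)$. For $C \subseteq G$ and $Y \subseteq G^{(0)}$ we put $C|_Y = C \cap s^{-1}(Y) \cap r^{-1}(Y)$, and we let $\langle C \rangle$ be the subgroupoid generated by $C$. The \textit{restriction} $G|_Y$ always has the relative topology. Two compact open subsets of $G^{(0)}$ are \textit{equivalent} if they are the source and range of an element of $\Bis(G)$. We put $[k] = \{1,\ldots,k\}$.

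Among \'etale groupoids, amenability passes to locally closed subgroupoids, products, transformation groupoids, equivalent groupoids, and increasing unions of open subgroupoids. It also holds for $G$ if it holds on an open invariant set and on its complement (\cite{adr}, \cite[Chapter 9]{will}). If $G$ is amenable then $C^*(G)$ is nuclear and satisfies the UCT (\cite{tu}). Conversely, if $C^*_r(G,\Sigma)$ is nuclear for some twist $\Sigma$ then $G$ is amenable (\cite{tak}). If $G$ is minimal and topologically principal then $C_r^*(G,\Sigma)$ is simple (\cite{arm}).

Cartan pairs are exactly the pairs $(C_r^*(G,\Sigma), C_0(G^{(0)}))$ with $G$ \'etale and topologically principal. The pair determines $G$, its \textit{Weyl groupoid}, and the Cartan subalgebra is a \textit{diagonal} if and only if $G$ is principal (\cite{kum}, \cite{ren3}). Two Cartan subalgebras of $A$ are \textit{conjugate} if an automorphism of $A$ carries one onto the other.

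An ample groupoid is \textit{AF} if it is principal and each compact open subset generates a compact subgroupoid. Its $C^*$-algebra is then AF, with $K_0$ generated by the classes of compact open sets of units, and every twist over it is trivial. Every AF algebra comes from an AF groupoid, its \textit{standard groupoid}, which is unique up to isomorphism (\cite[Section III.1]{ren}, \cite[Theorem 5.7]{power}). We also use that an extension of AF algebras is AF, and that AF algebras are classified by their scaled dimension groups (\cite[Chapters III and IV]{dav}).

\begin{Lemma} \label{lem finite orbits}
Let $G$ be principal and ample, and let $C \subseteq G$ be compact open. The set of points with infinite $\langle C \rangle$-orbit is compact and $\langle C \rangle$-invariant. It is empty if and only if $\langle C \rangle$ is compact.
\end{Lemma}

\begin{proof}
We may assume that $C = C^{-1} \supseteq s(C)$. The set is then the intersection of the decreasing sequence of compact sets $s(C^{n+1} \setminus C^n)$. It is empty if and only if $C^{n+1} = C^n$ for some $n$.
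\end{proof}

\begin{Definition}
A \textit{tower} in $G$ is a finite family $(e_{ij})_{i,j \in I}$ of nonempty elements of $\Bis(G)$ such that $e_{ij}e_{jk} = e_{ik}$, $e_{ij}^{-1} = e_{ji}$, and the \textit{levels} $e_{ii} \subseteq G^{(0)}$ are pairwise disjoint. Its \textit{height} is $|I|$.
\end{Definition}

Let $L$ be ample with compact unit space $Z$. The group $H_0(L)$ is the quotient of $C(Z,\IZ)$ by the functions $1_{s(U)} - 1_{r(U)}$, $U \in \Bis(L)$. For nonnegative $e,e' \in C(Z,\IZ)$ we write $e \sim e'$ if $e = \sum_i 1_{s(U_i)}$ and $e' = \sum_i 1_{r(U_i)}$ for finitely many $U_i \in \Bis(L)$.

\begin{Definition}
Let $Z'$ be a finite disjoint union of clopen subsets of $Z$ that cover $Z$, and let $p : Z' \to Z$ be the natural map. The groupoid
\[
p^*L = \{(z',g,z'') \in Z' \times L \times Z' : p(z') = r(g),\ p(z'') = s(g)\}
\]
is called an \textit{amplification} of $L$. For $f \in C(Z',\IZ)$ we put $p_*f(z) = \sum_{p(z') = z} f(z')$.
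\end{Definition}

The algebra $C^*(p^*L)$ is a full corner in a matrix algebra over $C^*(L)$, and $p_*$ induces an isomorphism $H_0(p^*L) \cong H_0(L)$.

\begin{Lemma} \label{lem cancellation}
\begin{enumerate}[(i)]
\item If $e,e' \ge 0$ have the same class in $H_0(L)$, then $e + t \sim e' + t$ for all large integers $t$.
\item Let $V, Z_0 \subseteq Z'$ be clopen, with $p|_{Z_0}$ a homeomorphism onto $Z$. If $p_*1_V \sim c$ for a constant $c$, then $V$ is the disjoint union of $c$ clopen sets equivalent to $Z_0$ in $p^*L$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) We have $e - e' = u - v$ with $u \sim v$. For $t \ge \max u$ we get $e + t = (e - u + t) + u \sim (e - u + t) + v = e' + t$.

(ii) Let the $U_i$ implement $p_*1_V \sim c$. Partition $V$ into copies of the sets $s(U_i)$, and $Z \times [c]$ into copies of the sets $r(U_i)$. The $U_i$ then define a homeomorphism $V \to Z \times [c]$, and the preimage of each $Z \times \{j\}$ is equivalent to $Z_0$.
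\end{proof}

We write $\CQ$ for the universal UHF algebra. The following is a special case of the classification theorem \cite[Corollary D]{tww}, whose hypothesis of finite nuclear dimension is supplied by \cite[Theorem A]{cetww}.

\begin{Theorem} \label{thm classification}
Let $B$ be unital, simple and nuclear, satisfying the UCT, with $B \cong B \otimes \CQ$ and with a unique tracial state. If $K_1(B) = 0$ and $(K_0(B),K_0(B)_+,[1]_0) \cong (\IQ,\IQ_+,1)$, then $B \cong \CQ$.
\end{Theorem}

\section{The examples}
\label{section examples}

Throughout this section and the next, $H$ is an amenable ample groupoid with compact unit space $Y$. We also fix a nonempty set $\Theta$ of primes, and let $O = O_\Theta = \prod_{p \in \Theta} \IZ_p$ be the product of the rings of $p$-adic integers. The group $\IZ$ acts freely and minimally on $O$ by translation. The choice of $\Theta$ will not matter until section \ref{section counting}. We put $\CH = H \times (\IZ \ltimes O)$.

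Cover $H \setminus Y$ by sets $U_i \in \Bis(H)$, $i \in \IN$, that are disjoint from $Y$. Let $\mathsf{A} = \{*\} \sqcup \{1,2,3\}^\IN$.

\begin{Definition}
A \textit{configuration} is a triple $w = (y,o,\sigma)$, with $y \in Y$, $o \in O$ and $\sigma : H_y \times \IZ \to \mathsf{A}$, such that
\begin{enumerate}[(C1)]
\item if $\sigma(h,k)$ and $\sigma(h,l)$ both differ from $*$, then they are equal;
\item if $u \in U_i$, and $\sigma(h,k)$ and $\sigma(uh,k)$ both differ from $*$, then their $i$th coordinates are different.
\end{enumerate}
The \textit{support} of $w$ is $S(w) = \sigma^{-1}(*)$. An \textit{end} of $w$ is a point $(h,k) \in S(w)$ such that $(h,k+1) \notin S(w)$ or $(h,k-1) \notin S(w)$.
\end{Definition}

We give the set $\Conf$ of configurations the weakest topology in which $y$ and $o$ are continuous and, for $U \in \Bis(H)$ and $k \in \IZ$, the value $\sigma(Uy,k)$ is continuous on the set where $y \in s(U)$. Writing $H$ as a countable disjoint union of compact open bisections, we see that $\Conf$ is a closed subset of a countable product of compact totally disconnected metrizable spaces. The groupoid $H \times \IZ$ acts continuously on $\Conf$ by
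\[
(h,k)(s(h),o,\sigma) = (r(h), o+k, \sigma'), \qquad \sigma'(g,l) = \sigma(gh,l+k).
\]
Thus $S(\gamma w) = S(w)\gamma^{-1}$, and the same formula holds for the set of ends.

\begin{Lemma} \label{lem stabilizers}
The stabilizer of $(y,o,\sigma)$ is $H_y^y \times \{0\}$ if $\sigma \equiv *$, and is trivial otherwise.
\end{Lemma}

\begin{proof}
If $(h,k)$ fixes the configuration then $o + k = o$, so $k = 0$. Suppose that $h \ne y$ and $\sigma(g,l) \ne *$. Then $u = ghg^{-1}$ belongs to some $U_i$, and $\sigma(ug,l) = \sigma(gh,l) = \sigma(g,l)$, contrary to (C2). The remaining assertion is clear.
\end{proof}

Choose a sequence $(y_n)$ that enters every nonempty open subset of $Y$ infinitely often, and compact open sets $Y \subseteq C_1 \subseteq C_2 \subseteq \cdots$ with union $H$. For each $n \ge 1$ enumerate $C_n \cap H_{y_n}$ as $h_1,\ldots,h_{m_n}$, and let $w_n = (y_n,0,\sigma_n)$ be a configuration with support
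\[
S(w_n) = \{(h_j,k) : 1 \le j \le m_n,\ |k| \le jn\}.
\]
Such a configuration exists: for each $i$ the graph on $H_{y_n}$ with edges $\{h,uh\}$, $u \in U_i$, has no loops and has degree at most two, so it can be colored with three colors. The ends of $w_n$ are the points $(h_j,\pm jn)$. The essential feature of this choice is that
\begin{equation} \label{eqn separated}
\text{the $\IZ$-coordinates of distinct ends of $w_n$ differ by at least $n$.}
\end{equation}

\begin{Definition}
Let $W_n = \{(\gamma w_n, n) : \gamma \in S(w_n)\}$, and let $W$ be the closure of $\bigcup_n W_n$ in $\Conf \times (\IN \cup \{\infty\})$. We omit the last coordinate from the notation. Let $\partial W = W \setminus \bigcup_n W_n$, and let $W^0 \subseteq \partial W$ be the set of configurations in $W$ that have no end. Let
\[
P = \{(\gamma,w) : w \in W,\ \gamma \in S(w)\}
\]
be the restriction to $W$ of the transformation groupoid of $H \times \IZ$.
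\end{Definition}

The set $W$ is the intersection of a closed invariant set with the clopen set where $\sigma(y,0) = *$. Hence $P$ is ample and amenable. Each $W_n$ is a finite clopen orbit of $P$ with trivial isotropy.

\begin{Lemma} \label{lem structure of W}
\begin{enumerate}[(i)]
\item Each $w \in \partial W \setminus W^0$ has exactly one end $\epsilon(w)$, and $\epsilon : \partial W \setminus W^0 \to H \times \IZ$ is continuous.
\item $W^0$ is closed and invariant, and $P|_{W^0} = P^0 \times (\IZ \ltimes O)$ for an amenable ample groupoid $P^0$.
\item $W^0$ contains every configuration with $\sigma \equiv *$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) If $(h,k)$ is an end of $w$ and $h \in U \in \Bis(H)$, then every configuration near $w$ has an end in $U \times \{k\}$. So two distinct ends of $w \in \partial W$ would contradict \eqref{eqn separated} for large $n$. The same observation gives continuity.

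(ii) Having an end is an open and invariant condition. If $w \in W^0$ then $\sigma(h,k)$ does not depend on $k$, by (C1). Therefore $\IZ$ acts on $W^0$, and changes only the coordinate $o$. Since $W^0$ is closed and the action on $O$ is minimal, $W^0$ is the product of $O$ with a set of pairs $(y,\sigma)$. We let $P^0$ be the restriction to this set of the transformation groupoid of $H$.

(iii) If a subsequence of $(y_n)$ converges to $y$, the corresponding $w_n$ converge to $(y,0,*)$. Now use (ii).
\end{proof}

Next we couple $P$ with the binary shift. Let $\Omega$ be the compact space of finite and infinite words in $\{0,1\}$, and let
\[
\CT = \{(\mu\eta, |\mu| - |\nu|, \nu\eta) : \mu,\nu \text{ finite words},\ \eta \in \Omega\}
\]
be the usual groupoid of the Toeplitz extension of $\mathcal{O}_2$. It is ample and amenable. Define $a : W \to \IN \cup \{\infty\}$ by
\[
a((h,k)w_n) = k + (m_n + 1)n, \qquad a = \infty \text{ on } \partial W.
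\]
Since $a \ge n$ on $W_n$, the function $a$ is continuous. Moreover $a((h,k)w) = a(w) + k$ whenever $((h,k),w) \in P$.

\begin{Definition} \label{def L}
Let $Z = \{(w,\xi) \in W \times \Omega : |\xi| = a(w)\}$, and
\[
L = \bigl\{ \bigl( ((h,k),w), (\xi',k,\xi) \bigr) \in P \times \CT : (w,\xi) \in Z \bigr\}.
\]
Let $M_n$ and $Z^0$ be the parts of $Z$ lying over $W_n$ and $W^0$. Let $\psi : L \to \CH$ be the homomorphism that retains only $h$, $k$ and the coordinate $o$ of $w$.
\end{Definition}

The pairs in $P \times \CT$ with equal integer coordinates form a clopen subgroupoid, and $Z$ is a compact invariant set for it. Hence $L$ is ample and amenable. Let $\CC$ be the groupoid on $O \times \{0,1\}^\IN$ consisting of the pairs $((k,o),(\xi',k,\xi))$ in $(\IZ \ltimes O) \times \CT$ with $\xi$ infinite. It is principal, and by Lemma \ref{lem structure of W},
\begin{equation} \label{eqn product}
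L|_{Z^0} = P^0 \times \CC.
\end{equation}

\begin{Lemma} \label{lem basic L}
\begin{enumerate}[(i)]
\item Each $M_n$ is a finite clopen orbit with trivial isotropy, and $\bigcup_n M_n$ is dense in $Z$.
\item Both $\CH$ and $H$ are isomorphic to restrictions of $L$ to compact sets.
\item Nontrivial isotropy occurs only in $Z^0$, and each nontrivial isotropy group is isomorphic to one of $H$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Any two finite words are joined by exactly one element of $\CT$, which gives the first assertion. For the second, approximate $w \in \partial W$ by $w' \in W_n$ with $n$ large, and an infinite word by its prefix of length $a(w')$.

(ii) Restrict to the points with $\sigma \equiv *$ and $\xi = 000\cdots$ to get $\CH$. Restrict further to $o = 0$ to get $H$.

(iii) By Lemma \ref{lem stabilizers} an isotropy element has $k = 0$, so its component in $\CT$ is a unit. Now apply that lemma again.
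\end{proof}

\begin{Lemma} \label{lem bounded}
Let $C \subseteq L$ be compact, $B \subseteq \CH$ finite, and $z \in Z$. There are only finitely many elements of $L_z$ of the form $g_l \cdots g_1$, with $g_i \in C \cup C^{-1}$ and $\psi(g_i \cdots g_1) \in B$ for all $i$.
\end{Lemma}

\begin{proof}
Let $z = (w,\xi)$. We may assume that $\xi$ is infinite, as otherwise $L_z$ is finite. Choose $b$ so that $|k| \le b$ on $B$, and so that each element of $C \cup C^{-1}$ replaces a prefix of length at most $b$. Write $\xi = \xi_0 \eta$ with $|\xi_0| = 2b$. By induction on $i$, the range of $g_i \cdots g_1$ has word $\xi_i \eta$ with $|\xi_i| = 2b + k_i \in [b,3b]$, where $k_i$ is the integer coordinate of $g_i \cdots g_1$. Thus only finitely many words occur. An element of $L_z$ is determined by its image under $\psi$ and the word of its range.
\end{proof}

\begin{Proposition} \label{prop AF ideal}
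$L|_{Z \setminus Z^0}$ is an AF groupoid.
\end{Proposition}

\begin{proof}
It is principal by Lemma \ref{lem basic L}. Let $C$ be a compact open subset. By Lemma \ref{lem finite orbits} it suffices to show that $\langle C \rangle_z$ is finite for each $z = (w,\xi)$, and we may assume that $w \in \partial W$. By Lemma \ref{lem structure of W}(i), the ends of the configurations in $\partial W$ that occur in $s(C) \cup r(C)$ lie in a compact set $C' \subseteq H \times \IZ$. If $\gamma$ is the component in $H \times \IZ$ of an element of $\langle C \rangle_z$, then $\epsilon(w)\gamma^{-1} = \epsilon(\gamma w) \in C'$. Hence $\gamma$ lies in the finite set $(C')^{-1}\epsilon(w)$, and Lemma \ref{lem bounded} applies.
\end{proof}

\section{$K$-theory of $C^*(L)$}
\label{section K-theory}

\begin{Proposition} \label{prop K-theory}
$K_1(C^*(L)) \otimes \IQ = 0$, and $K_0(C^*(L)) \otimes \IQ$ is spanned by the classes of clopen subsets of $Z$.
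\end{Proposition}

\begin{proof}
Replacing $O$ by a finite quotient $\IZ/n\IZ$ in the definition of $\CC$ gives the groupoid of a cycle of length $n$ with every edge doubled. The $K$-groups of this graph algebra are the cokernel and kernel of $1 - 2\Pi$, where $\Pi$ is a cyclic permutation matrix of size $n$. They are finite, since $\det(1 - 2\Pi) = 1 - 2^n$. As $C^*(\CC)$ is an inductive limit of these algebras, $K_*(C^*(\CC)) \otimes \IQ = 0$. By \eqref{eqn product} there is an exact sequence
\[
0 \longrightarrow C^*(L|_{Z \setminus Z^0}) \longrightarrow C^*(L) \longrightarrow C^*(P^0) \otimes C^*(\CC) \longrightarrow 0,
\]
and the quotient has trivial rational $K$-theory by the K\"unneth theorem. So the inclusion of the ideal is an isomorphism in rational $K$-theory. Now use Proposition \ref{prop AF ideal}.
\end{proof}

Summation over the finite orbit $M_n$ defines a linear functional $\pi_n$ on $H_0(L) \otimes \IQ$.

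\begin{Proposition} \label{prop separation}
The functionals $\pi_n$ separate the points of $H_0(L) \otimes \IQ$.
\end{Proposition}

\begin{proof}
Let $\Lambda = H_0(L) \otimes \IQ$, and let $\Lambda_0$ be the span of the classes of the points of $\bigcup_n M_n$. Since each $M_n$ is one orbit, the $\pi_n$ separate the points of $\Lambda_0$. For a clopen set $V \subseteq W$ and a finite word $\mu$, let $[V,\mu] \in \Lambda$ be the class of $\{(w,\xi) \in Z : w \in V,\ \xi \text{ begins with } \mu\}$. These classes span $\Lambda$. We write $[V]$ when $\mu$ is empty.

Words of equal length give equal classes, and only finitely many points of $Z$ have a word shorter than $\mu$. Hence $[V,\mu] \equiv 2^{-|\mu|}[V]$ modulo $\Lambda_0$. If $U \in \Bis(P)$ has constant integer coordinate $k = |\mu| - |\nu|$, then $[r(U),\mu] = [s(U),\nu]$. Therefore
\begin{equation} \label{eqn scaling}
[r(U)] \equiv 2^k [s(U)] \pmod{\Lambda_0}.
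\end{equation}

Let $E \subseteq W$ be the clopen set of configurations $(y,o,\sigma)$ for which $(y,0)$ is an end. Let $\Lambda_1$ be the span of $\Lambda_0$ and the classes $[V]$ with $V \subseteq E$. We claim that $\Lambda_1 = \Lambda$. Every orbit in $W \setminus W^0$ meets $E$, so \eqref{eqn scaling} and compactness give $[V] \in \Lambda_1$ whenever $V \cap W^0 = \varnothing$. Now let $V$ be any clopen subset of $W$. By Lemma \ref{lem structure of W}(ii), and since $O$ is profinite, $V \cap W^0$ is invariant under translation by some $k \ge 1$. Let $U$ be the set of elements of $P$ of the form $((y,k),w)$ with $y \in Y$ and $w \in V$. Both $s(U)$ and $r(U)$ have the same intersection with $W^0$ as $V$ does. By \eqref{eqn scaling} we get $(2^k - 1)[V] \in \Lambda_1$, which proves the claim.

Suppose that $\pi_n(x) = 0$ for all $n$. After multiplying $x$ by a positive integer, we may write $x$ as an element of $\Lambda_0$ plus the class of a function $(w,\xi) \mapsto f(w)$, where $f \in C(W,\IZ)$ is supported in $E$. For all large $n$,
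\[
0 = \pi_n(x) = \sum_{w \in E \cap W_n} 2^{a(w)} f(w).
\]
By \eqref{eqn separated} the exponents in this sum differ from each other by at least $n$. If some term is nonzero, then the nonzero term with least exponent has $f(w)$ divisible by $2^n$. This is impossible when $2^n > \max|f|$. Thus $f$ vanishes on $W_n$ for all large $n$, and hence on $\partial W$. So $x \in \Lambda_0$, and $x = 0$.
\end{proof}

\begin{Definition}
An amenable ample groupoid with compact unit space is \textit{admissible} if it has a sequence of finite orbits $M_n$, with trivial isotropy and dense union, for which the conclusions of Propositions \ref{prop K-theory} and \ref{prop separation} hold.
\end{Definition}

We have shown that $L$ is admissible. An amplification of an admissible groupoid is admissible, with the orbits $p^{-1}(M_n)$.

\section{A groupoid for the universal UHF algebra}
\label{section UHF}

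Let $L$ be admissible, with unit space $Z$. We first describe one step of an inductive system. Choose an integer $b \ge 1$ and strictly positive functions $e_1,\ldots,e_m \in C(Z,\IZ)$. Put $Z^{e} = \{(z,j) : 1 \le j \le e(z)\}$ and
\[
Z' = (Z \times [b]) \sqcup \bigsqcup_{i=1}^m (M_i \times Z^{e_i}).
\]
We call $Z \times [b]$ the \textit{identity part} of $Z'$, and the rest the \textit{finite part}. There are two maps $p,\kappa : Z' \to Z$. Both send $(z,j)$ to $z$ on the identity part, while on the finite part
\[
p(x,(z,j)) = z, \qquad \kappa(x,(z,j)) = x.
\]
Let $L' = p^*L$. The groupoid $L$ acts on $Z'$, with anchor map $\kappa$, through the first coordinate. We regard $L \ltimes Z'$ as an open subgroupoid of $L'$ by
\begin{align*}
(g,(s(g),j)) &\mapsto \bigl( (r(g),j), g, (s(g),j) \bigr), \\
(g,(s(g),\zeta)) &\mapsto \bigl( (r(g),\zeta), z, (s(g),\zeta) \bigr), \qquad \zeta = (z,j) \in Z^{e_i}.
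\end{align*}
This map is injective because the $M_i$ have trivial isotropy. It gives unital inclusions $\Bis(L) \subseteq \Bis(L')$ and $C^*(L) \subseteq C^*(L')$.

\begin{Lemma} \label{lem one step}
Let $V_1,\ldots,V_l$ be nonempty clopen subsets of $Z$, and let $q \ge 1$. We can choose $b$, $m$ and the $e_i$ so that each $\kappa^{-1}(V_k)$ is a disjoint union of at least $qb$ clopen sets, all equivalent in $L'$ to $Z \times \{1\}$.
\end{Lemma}

\begin{proof}
Choose $m$ so that $\pi_1,\ldots,\pi_m$ separate the points of the span of the $[V_k]$ in $H_0(L) \otimes \IQ$, and so that $n_k := \sum_{i \le m} |M_i \cap V_k| > 0$ for all $k$. By linear algebra there are $\delta_i \in H_0(L) \otimes \IQ$ such that $x = \sum_{i \le m} \pi_i(x)\delta_i$ on this span. Clearing denominators and torsion, we find $b \ge 1$ and $f_i \in C(Z,\IZ)$ with
\[
b[V_k] = \sum_{i \le m} |M_i \cap V_k| \, [f_i] \quad \text{in } H_0(L), \text{ for all } k.
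\]
Put $e_i = c - f_i$, where $c$ is a large integer. Then
\[
p_* 1_{\kappa^{-1}(V_k)} = b 1_{V_k} + \sum_{i \le m} |M_i \cap V_k| \, e_i
\]
has the same class in $H_0(L)$ as the constant $cn_k$. Increasing $c$ by $t$ adds $tn_k$ to both functions. By Lemma \ref{lem cancellation}(i) we may therefore take $c \ge qb$ so large that $p_*1_{\kappa^{-1}(V_k)} \sim cn_k$ for all $k$. Now apply Lemma \ref{lem cancellation}(ii).
\end{proof}

\begin{Notation*}
\end{Notation*}
Given integers $d_n \ge 1$, we put $\Xi_n = [d_1] \times \cdots \times [d_n]$ and $\Xi = \prod_n [d_n]$, and we let $Q$ be the tail equivalence groupoid on $\Xi$. For $\alpha,\beta \in \Xi_n$ let $e_{\alpha\beta} \in \Bis(Q)$ be the bisection $\beta\eta \mapsto \alpha\eta$. Let $T_n$ be the finite inverse monoid of bisections that are unions of such $e_{\alpha\beta}$. Thus $T_n$ is a copy of the monoid of partial bijections of $\Xi_n$, and $T_{n-1} \subseteq T_n$.

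\begin{Theorem} \label{thm UHF model}
Let $L$ be admissible. There are a sequence $(d_n)$ and an amenable ample groupoid $J$ with unit space $\Xi$, containing $Q$ as an open subgroupoid, with the following properties.
\begin{enumerate}
\item $C^*(Q) \cong C^*(J) \cong \CQ$.
\item $L$ is isomorphic to the restriction of $J$ to a compact set, and every nontrivial isotropy group of $J$ is isomorphic to one of $L$.
\item $J$ is an increasing union of open subgroupoids $J_m$ with unit space $\Xi$, each having a continuous homomorphism to $L$ that is finite-to-one on source fibers.
\item $\Bis(J)$ is an increasing union of inverse submonoids $S_n \supseteq T_{n-1}$. There are homomorphisms $\rho_n : S_n \to T_n$, equal to the identity on $T_{n-1}$, such that $\rho_n(u)$ contains no unit whenever $u$ contains no unit.
\end{enumerate}
\end{Theorem}

\begin{proof}
We construct amplifications $L_n$ of $L$, with unit spaces $Z_n$ and maps $\kappa : Z_{n+1} \to Z_n$, and a tower in each $L_n$ whose levels partition $Z_n$. Start with $L_1 = L$ and the tower of height one. Suppose that $L_n$ and its tower $(e_{ij})$ are given. Partition $e_{11}$ into clopen sets $V_k$ so small that their translates by the $e_{i1}$ have images of diameter less than $1/n$ in each of $Z_1,\ldots,Z_n$. Let $L_{n+1} = L_n'$ be given by Lemma \ref{lem one step}, with $q = n$. Then $\kappa^{-1}(e_{11})$ is partitioned into mutually equivalent clopen sets, each contained in some $\kappa^{-1}(V_k)$. If $u_a$ is a bisection from the first of them to the $a$th, the sets $e_{i1}u_au_{a'}^{-1}e_{1j}$ form the next tower. It refines the preceding one.

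Let $\Xi' = \varprojlim Z_n$. Each $L_n$ acts on $\Xi'$, and $L_n \ltimes \Xi'$ is an open subgroupoid of $L_{n+1} \ltimes \Xi'$. Their union $J'$ is ample and amenable. By compactness $\Bis(J') = \bigcup_n \Bis(L_n)$, so $C^*(J')$ is the inductive limit of the $C^*(L_n)$. Every clopen subset of $\Xi'$ is a union of levels of one of the towers.

Let $Q'$ be the tail equivalence groupoid on $\prod_n [n]$, so that $C^*(Q') = \CQ$, and put $J = J' \times Q'$. Let $\widehat L_m$ be the product of $L_m$ with the full equivalence relation on $[1] \times \cdots \times [m]$. Then $J$ is the union of the groupoids $J_m = \widehat L_m \ltimes J^{(0)}$, which proves (3). The tower of $L_m$ gives a tower in $\widehat L_m$ of height divisible by $m!$. These towers, or any subsequence of them, identify $J^{(0)}$ with a space $\Xi$ in such a way that their union is $Q$, and $C^*(Q) \cong \CQ$.

For (4) we choose the subsequence $1 = m_0 < m_1 < \cdots$ inductively. Let $T_{n-1}$ come from the tower of $\widehat L_{m_{n-1}}$, and let $S_n = \Bis(\widehat L_{m_{n-1}})$. Take a finite orbit $M$ of $\widehat L_{m_{n-1}}$ with trivial isotropy, and choose $m_n \ge |M|$. Then $|M|$ divides $|\Xi_n|$. The monoid $S_n$ acts by partial bijections on the disjoint union of $|\Xi_n|/|M|$ copies of $M$. This set and $\Xi_n$ are isomorphic as $T_{n-1}$-sets, since each is a disjoint union of copies of $\Xi_{n-1}$ and they have the same size. Identifying them defines $\rho_n$. A bisection containing no unit has no fixed point in $M$.

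For (2), consider the isotropy group of $J'$ at $(z_n) \in \Xi'$. It is the union of the stabilizers of this point in the $L_n$. If $z_{n+1}$ is in the finite part then $z_n$ has trivial isotropy in $L_n$. So if this happens infinitely often the group is trivial. Otherwise $z_{n+1} = (z_n,j_n)$ for all large $n$. The stabilizer is then eventually the whole isotropy group of $L_n$ at $z_n$, and the connecting maps are isomorphisms. The isotropy groups of $L_n$ are those of $L$. Finally, the restriction of $J'$ to the set where $z_{n+1} = (z_n,1)$ for all $n$ is $L$. Since $Q'$ is principal, both assertions pass to $J$.

It remains to identify $C^*(J) = C^*(J') \otimes \CQ$. The groupoid $J$ is minimal because it contains $Q$, and it has a point of trivial isotropy by (2). Hence $C^*(J)$ is simple. It is also nuclear and satisfies the UCT.

Each $C^*(L_n)$ has a finite dimensional representation, so $C^*(J')$ has a tracial state. Let $\tau$ and $\tau'$ be two of them. They agree on the levels of the towers, and hence on all clopen sets. Let $p_n$ be the characteristic function of the identity part of $Z_{n+1}$. By Lemma \ref{lem one step}, $\tau(p_n) = \tau'(p_n) \le 1/n$. If $x \in C^*(L_n)$ then $x$ commutes with $p_n$, and $x(1 - p_n)$ lies in a finite dimensional algebra whose diagonal matrix units are characteristic functions of clopen sets. The two traces agree on that algebra, so $|\tau(x) - \tau'(x)| \le 2\|x\|/n$. As this holds for all large $n$, we get $\tau = \tau'$. Thus $C^*(J)$ has a unique tracial state.

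We have $K_*(C^*(J)) = \varinjlim K_*(C^*(L_n)) \otimes \IQ$. Since the $L_n$ are admissible, $K_1$ is zero and $K_0$ is spanned by classes of clopen sets. Each such class is a rational multiple of $[1]_0$, so $K_0 = \IQ[1]_0$. The trace and the unital copy of $\CQ$ show that $[1]_0 \ne 0$ and that the positive cone is $\IQ_+[1]_0$. By Theorem \ref{thm classification}, $C^*(J) \cong \CQ$.
\end{proof}

\section{Enlarging an AF groupoid}
\label{section enlarging}

Let $R$ be an AF groupoid with unit space $X$, such that $C^*(R)$ is not type I, and fix a metric on $X$. Let $J$ be as in Theorem \ref{thm UHF model}. We begin with a version of Glimm's construction (\cite{glimm}; compare \cite{matui}).

\begin{Lemma} \label{lem Glimm}
There are compact open subgroupoids $R_0 \subseteq R_1 \subseteq \cdots$ with union $R$, and for each $n$ a tower $(f_{\alpha\beta})_{\alpha,\beta \in \Xi_n}$ in $R_n$, with the following properties. Here $N_n = \bigcup_{\alpha \in \Xi_n} f_{\alpha\alpha}$.
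\begin{enumerate}[(i)]
\item $f_{\alpha j,\beta j} \subseteq f_{\alpha\beta}$ for $j \in [d_{n+1}]$.
\item Each level $f_{\alpha\alpha}$ has diameter at most $1/n$ (for $n \ge 1$), and is not contained in $N_{n+1}$.
\item $R_n|_{N_n} = \bigcup_{\alpha,\beta \in \Xi_n} f_{\alpha\beta}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If every orbit were discrete in its relative topology, then each would be open in its closure, and the orbit space would be $T_0$. But the $C^*$-algebra of a principal groupoid with $T_0$ orbit space is type I (\cite{clark}). So some orbit $\mathcal{O}$ is not discrete. It then has no isolated points, and an open set that meets $\mathcal{O}$ contains infinitely many of its points.

We construct the towers so that their levels meet $\mathcal{O}$. Let $R_0 = N_0$ be any compact open subset of $X$ meeting $\mathcal{O}$. Suppose that stage $n$ is complete. Write $d = d_{n+1}$, and write $1$ for $(1,\ldots,1) \in \Xi_n$. Let $R'$ be a compact open subgroupoid containing $R_n$ and the $n$th member of a fixed compact exhaustion of $R$. Its orbits are finite, so there are $x_0,\ldots,x_d \in f_{11} \cap \mathcal{O}$ in distinct $R'$-orbits.

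Choose $U_1,\ldots,U_d \in \Bis(R)$ with common source $U_1 \subseteq X$, such that $U_j$ takes $x_1$ to $x_j$. Shrink the source so that the sets $r(U_j)$ are disjoint subsets of $f_{11} \setminus \{x_0\}$, and so that their translates by the $f_{\alpha 1}$ have diameter at most $1/(n+1)$. The compact set $R' \setminus X$ has no element with both source and range in $\{x_1,\ldots,x_d\}$. So by shrinking again we may assume the same for $\bigcup_j r(U_j)$. Put
\[
f_{\alpha i,\beta j} = f_{\alpha 1}U_iU_j^{-1}f_{1\beta}, \qquad R_{n+1} = \langle R' \cup U_1 \cup \cdots \cup U_d \rangle.
\]
Then (i) and (ii) hold, and $R_{n+1}$ is compact because $R$ is AF.

An element of $R'|_{N_{n+1}}$, multiplied on both sides by elements of the $n$th tower, gives an element of $R'$ with source and range in $\bigcup_j r(U_j)$. This must be a unit. Hence $R'|_{N_{n+1}}$ lies in the new tower. The $U_j$ have source and range in $N_{n+1}$, so every element of $R_{n+1}|_{N_{n+1}}$ is a product of elements of $R'|_{N_{n+1}}$ and of the $U_j^{\pm 1}$. This proves (iii).
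\end{proof}

By (i) and (ii) we may identify $\bigcap_n N_n$ with $\Xi$, and it is nowhere dense in $X$. By (iii), $R|_\Xi = Q$. Let $\theta_n : T_n \to \Bis(R_n)$ be the homomorphism that preserves disjoint unions and sends $e_{\alpha\beta}$ to $f_{\alpha\beta}$. The compact open set $\Delta_n = N_n \setminus N_{n+1}$ is invariant under the $n$th tower. If $t \in T_n$ and $m \ge n$, then $\theta_m(t)$ is the restriction of $\theta_n(t)$ to $N_m$.

\begin{Definition}
For $u \in S_n$ let $u^{(n)}$ be the partial bijection of $N_n = \Xi \sqcup \bigsqcup_{m \ge n} \Delta_m$ that acts as $u$ on $\Xi$, and as $\theta_m(\rho_m(u))$ on $\Delta_m$.
\end{Definition}

The map $u \mapsto u^{(n)}$ is a homomorphism, and $u^{(m)}$ is the restriction of $u^{(n)}$ to $N_m$ when $m \ge n$. By Theorem \ref{thm UHF model}(4),
\begin{equation} \label{eqn agree}
t^{(n)} = \theta_n(t) \quad \text{for } t \in T_{n-1}.
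\end{equation}

\begin{Lemma}
Each $u^{(n)}$ is a homeomorphism between compact open subsets of $X$.
\end{Lemma}

\begin{proof}
For large $m$ we have $s(u) \in T_{m-1}$. By \eqref{eqn agree} the domain of $u^{(m)}$ is then the compact open set $\theta_m(s(u))$, and $u^{(n)}$ is the union of $u^{(m)}$ and finitely many elements of $\Bis(R)$. Continuity is clear on the open sets $\Delta_m$. Let $\xi \in s(u)$. The sets $\theta_m(V)$, with $V \subseteq \Xi$ a clopen neighborhood of $u(\xi)$ and $m$ large, form a neighborhood base at $u(\xi)$ in $X$. By \eqref{eqn agree}, for large $m$ the map $u^{(n)}$ carries the neighborhood $\theta_m(u^{-1}Vu)$ of $\xi$ into $\theta_m(V)$. Thus $u^{(n)}$ is continuous, and the same argument applies to $u^{-1}$.
\end{proof}

\begin{Definition} \label{def G}
Let $G$ be the groupoid of germs of the inverse semigroup of partial homeomorphisms of $X$ generated by $\Bis(R)$ and all the $u^{(n)}$.
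\end{Definition}

Since $R$ is principal, it is an open subgroupoid of $G$. The germs of $u^{(n)}$ at points outside $\Xi$ belong to $R$.

\begin{Proposition} \label{prop structure of G}
$G$ is Hausdorff, ample and topologically principal. We have $G|_\Xi \cong J$, and with this identification $G = R \cup RJR$. Every nontrivial isotropy group of $G$ is isomorphic to one of $J$.
\end{Proposition}

\begin{proof}
For $g \in u \in S_n$ let $\iota(g)$ be the germ of $u^{(n)}$ at $s(g)$. If also $g \in u'$, then $uV = u'V$ for a clopen neighborhood $V$ of $s(g)$ in $\Xi$. So $u^{(m)}$ and $(u')^{(m)}$ agree on $\theta_m(V)$ for large $m$. Hence $\iota$ is a well defined homomorphism, and by \eqref{eqn agree} it is the identity on $Q = R|_\Xi$.

If $g$ is not a unit, choose $u \ni g$ containing no unit. By Theorem \ref{thm UHF model}(4), $u^{(n)}$ has no fixed point outside $\Xi$. Since $\Xi$ is nowhere dense, no germ of $u^{(n)}$ is a unit. Thus $\iota$ is injective, and $\iota(g)$ has a neighborhood in $G$ containing no unit. The germs of $u^{(n)}$ over $\Xi$ are exactly $\iota(u)$, so $\iota$ is a homeomorphism onto its image. We now omit $\iota$.

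Every element of $G$ is a product of elements of $R$ and of $J$. Since $R|_\Xi \subseteq J$, it follows that $G = R \cup RJR$ and $G|_\Xi = J$. So every nontrivial isotropy element is conjugate, by an element of $R$, to an element of $J$. This proves the assertion about isotropy groups. It also shows that every nonunit has a neighborhood containing no unit. Hence $X$ is closed in $G$, and $G$ is Hausdorff. Finally, the points with nontrivial isotropy lie in the $R$-saturation of $\Xi$, which is meager.
\end{proof}

\section{Identifying $C^*(G)$}
\label{section identifying}

We can now state the main result.

\begin{Theorem} \label{main theorem}
Let $A$ be an AF algebra that is not type I, and let $R$ be its standard groupoid, with unit space $X$. Let $H$ be an amenable ample groupoid. There is an amenable, topologically principal, ample groupoid $G$ with unit space $X$, containing $R$ as an open subgroupoid, such that
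\begin{enumerate}
\item $C^*(G) \cong A$, and the inclusion $C^*(R) \subseteq C^*(G)$ induces an isomorphism of scaled dimension groups;
\item $H \cong G|_Y$ for a locally closed set $Y \subseteq X$, which is compact if $H^{(0)}$ is compact;
\item every nontrivial isotropy group of $G$ is isomorphic to an isotropy group of $H$.
\end{enumerate}
In particular, $G$ is principal if $H$ is.
\end{Theorem}

For the proof we need a filtration of the groupoid $G$ of Definition \ref{def G}. Put
\[
\widetilde J_n = J \cup \bigcup_{m \ge n} R_m|_{\Delta_m}, \qquad G_n = R_n \cup R_n \widetilde J_n R_n,
\]
and let $X_n$ be the $R_n$-saturation of $\Xi$.

\begin{Lemma} \label{lem filtration}
The $G_n$ form an increasing sequence of open subgroupoids with union $G$. The set $X_n$ is compact and $G_n$-invariant, and outside $X_n$ the groupoid $G_n$ is contained in $R$. There is a map $p : X_n \to \Xi$ such that the pair $(G_n \cap R)|_{X_n} \subseteq G_n|_{X_n}$ is isomorphic to the pair of amplifications $p^*Q \subseteq p^*J$.
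\end{Lemma}

\begin{proof}
The set $\widetilde J_n$ is a subgroupoid with unit space $N_n$. It is open, because it contains all germs of $u^{(m)}$ for $m \ge n$. By Lemma \ref{lem Glimm} it contains $R_n|_{N_n}$. It follows that $G_n$ is an open subgroupoid with $G_n|_{N_n} = \widetilde J_n$. Since $\widetilde J_n \subseteq \widetilde J_{n+1} \cup R_n$, the sequence is increasing, and its union is $R \cup RJR = G$.

The set $X_n$ is compact because $R_n$ is compact. Since $\Xi$ is invariant under $\widetilde J_n$, we have $X_n \cap N_n = \Xi$, and $X_n$ is invariant under $G_n$. Outside $\Xi$ the groupoid $\widetilde J_n$ lies in $R$, which gives the assertion about the complement of $X_n$. Finally, $\Xi$ is clopen in $X_n$. So $X_n \setminus \Xi$ is a finite disjoint union of relatively clopen sets, each carried onto a clopen subset of $\Xi$ by a bisection in $R_n$. These bisections, with the identity on $\Xi$, define $p$ and the isomorphism.
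\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
If $H^{(0)}$ is not compact we adjoin a unit at infinity, with trivial orbit and isotropy. The result is again ample and amenable, so we may assume that $H^{(0)}$ is compact. Form $L$ from $H$ as in Definition \ref{def L}, form $J$ from $L$ as in Theorem \ref{thm UHF model}, and form $G$ from $J$ and $R$ as in Definition \ref{def G}. Assertions (2) and (3) follow from Lemma \ref{lem basic L}, Theorem \ref{thm UHF model}(2) and Proposition \ref{prop structure of G}.

An open subgroupoid of $R$ is AF. So Lemma \ref{lem filtration} shows that each $G_n$ is amenable, and hence so is $G$. Put $B_n = C^*(G_n \cap R)$ and $A_n = C^*(G_n)$, and let $I_n$ be the AF ideal corresponding to the complement of $X_n$. We have a commutative diagram with exact rows, whose vertical maps are inclusions:
\[
\begin{array}{ccccccccc}
0 & \to & I_n & \to & B_n & \to & C^*(p^*Q) & \to & 0 \\
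 & & \| & & \downarrow & & \downarrow & & \\
0 & \to & I_n & \to & A_n & \to & C^*(p^*J) & \to & 0.
\end{array}
\]
Both quotients are corners in matrix algebras over $\CQ$, so both are isomorphic to $\CQ$. Thus $A_n$ is AF. The inclusion of the quotients is unital, so it induces an isomorphism of scaled dimension groups. By the five lemma $K_0(B_n) \to K_0(A_n)$ is an isomorphism of groups.

Let $e \in A_n$ be a projection. Its image in $C^*(p^*J)$ is unitarily equivalent to a projection in $C^*(p^*Q)$. The unitary group of $\CQ$ is connected, so the unitary lifts to a unitary $v$ in the unital algebra $A_n$. The diagram shows that $B_n$ is the full preimage of $C^*(p^*Q)$, and hence $vev^* \in B_n$. Therefore the isomorphism carries the scale onto the scale. In an AF algebra the scale generates the positive cone, so it is an isomorphism of scaled dimension groups.

Since $C^*(R) = \overline{\bigcup_n B_n}$ and $C^*(G) = \overline{\bigcup_n A_n}$, the algebra $C^*(G)$ is AF and the inclusion of $C^*(R)$ induces an isomorphism of scaled dimension groups. By Elliott's theorem $C^*(G) \cong C^*(R) = A$.
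\end{proof}

\begin{Corollary} \label{cor isotropy}
Let $A$ be an AF algebra that is not type I.
\begin{enumerate}
\item An ample groupoid is a restriction, to a locally closed set, of the Weyl groupoid of some Cartan subalgebra of $A$ if and only if it is amenable.
\item A countable group $\Gamma$ is an isotropy group of such a Weyl groupoid if and only if it is amenable. In that case the Cartan subalgebra can be chosen isomorphic to the standard diagonal, with every nontrivial isotropy group isomorphic to $\Gamma$.
\item $A$ has continuum many pairwise nonconjugate Cartan subalgebras that are isomorphic to the standard diagonal but are not diagonals.
\end{enumerate}
\end{Corollary}

\begin{proof}
Since $A$ is nuclear, the Weyl groupoid of any Cartan subalgebra is amenable. This gives necessity in (1) and (2). Sufficiency follows from Theorem \ref{main theorem}, with $H = \Gamma$ in (2). For (3), note that there are continuum many isomorphism classes of countable abelian groups.
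\end{proof}

\section{Counting diagonals}
\label{section counting}

Isotropy cannot distinguish diagonals, so we need another invariant. In this section $H$ is principal with compact unit space, and $G$ is the groupoid constructed in the proof of Theorem \ref{main theorem}. By Lemma \ref{lem basic L}(ii), $\CH = H \times (\IZ \ltimes O_\Theta)$ is a restriction of $G$ to a compact set. The next lemma says that $\CH$ accounts for all failure of $G$ to be AF.

\begin{Lemma} \label{lem control}
Let $C \subseteq G$ be compact. There are an open subgroupoid $G' \supseteq C$, a compact $G'$-invariant set $F$, and a continuous homomorphism $\phi : G'|_F \to \CH$, such that
\begin{enumerate}[(i)]
\item $G'$ is AF outside $F$;
\item if $C' \subseteq G'|_F$ is compact, $x \in F$, and $\phi(\langle C' \rangle_x)$ is finite, then $\langle C' \rangle_x$ is finite.
\end{enumerate}
\end{Lemma}

\begin{proof}
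Choose $n$ with $C \subseteq G_n$, and let $F = X_n$. Lemma \ref{lem filtration} gives a continuous homomorphism $G_n|_F \to J$ that is finite-to-one on source fibers. It maps $C|_F$ into one of the subgroupoids $J_m$ of Theorem \ref{thm UHF model}(3). Let $G'$ be the union of the preimage of $J_m$ and the part of $G_n$ outside $F$. This is an open subgroupoid satisfying (i). Let $\phi$ be the composition $G'|_F \to J_m \to L \xrightarrow{\psi} \CH$. The first two maps are finite-to-one on source fibers, so (ii) follows from Lemma \ref{lem bounded}.
\end{proof}

The \textit{dynamic asymptotic dimension} $\dad(G)$ of \cite{gwy} can be described as follows for a principal ample groupoid. It is the least $d$ such that, for every compact open $C \subseteq G$, the set $s(C) \cup r(C)$ has a partition into compact open sets $V_0,\ldots,V_d$ with each $\langle C|_{V_i} \rangle$ compact. It is zero exactly for AF groupoids, and it is a lower bound for the diagonal dimension used in \cite{kw} (\cite[Theorem 6.7]{llw}).

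\begin{Proposition} \label{prop dad}
$\dad(G) = \dad(\CH)$.
\end{Proposition}

\begin{proof}
Restricting partitions shows that $\dad(\CH) \le \dad(G)$. Suppose that $d = \dad(\CH)$ is finite. Let $C \subseteq G$ be compact open, and apply Lemma \ref{lem control}. Choose a compact open set in $\CH$ containing $\phi(C|_F)$ and all units, and a partition of $\CH^{(0)}$ into $d+1$ sets for it as in the definition. Pull this partition back to $F$, and extend the result to a partition $V_0,\ldots,V_d$ of $s(C) \cup r(C)$ into compact open sets. By Lemma \ref{lem control}(ii) the orbits of $\langle C|_{V_i} \rangle$ in $F$ are finite. By Lemma \ref{lem finite orbits}, the points with infinite orbit therefore form a compact invariant set disjoint from $F$. This set is empty by Lemma \ref{lem control}(i). Hence $\langle C|_{V_i} \rangle$ is compact.
\end{proof}

\begin{Theorem} \label{thm many}
Let $A$ be an AF algebra that is not type I, and let $n \in \{1,2,\ldots,\infty\}$. Then $A$ has continuum many pairwise nonconjugate diagonals, all isomorphic to the standard diagonal, whose Weyl groupoids have dynamic asymptotic dimension $n$.
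\end{Theorem}

\begin{proof}
For a nonempty set $\Theta$ of primes take $H = \IZ^{n-1} \ltimes O_\Theta^{n-1}$, so that $\CH = \IZ^n \ltimes O_\Theta^n$. (Here $\IZ^\infty$ is the direct sum and $O_\Theta^\infty$ the product.) Let $G_\Theta$ be the resulting principal groupoid. A minimal Cantor action of $\IZ$ has dimension one (\cite{gwy}), and the dimension is subadditive for products (\cite{bon}). For a free action it is at least the asymptotic dimension of the group (\cite{gwy}, \cite{bon}). Hence $\dad(\CH) = n$, and $\dad(G_\Theta) = n$ by Proposition \ref{prop dad}.

Suppose that $G_\Theta \cong G_{\Theta'}$. By symmetry it suffices to prove that $\Theta \subseteq \Theta'$. The groupoid $\IZ \ltimes O_{\Theta'}$ is a restriction of $G_{\Theta'}$, and hence of $G_\Theta$. Apply Lemma \ref{lem control} in $G_\Theta$ to the compact set $C = \{1\} \times O_{\Theta'}$. Since $\langle C \rangle$ has infinite orbits, $O_{\Theta'}$ meets $F$. By minimality it is contained in $F$. We obtain a continuous homomorphism
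\[
\phi : \IZ \ltimes O_{\Theta'} \to \IZ^n \ltimes O_\Theta^n
\]
under which every source fiber has infinite image.

Every locally constant function on $O_{\Theta'}$ has a period whose prime factors lie in $\Theta'$. Let $q$ be such a period for the $\IZ^n$-component of $\phi(1,o)$. Then the $\IZ^n$-component $v$ of $\phi(q,o)$ does not depend on $o$, and $v \ne 0$ because source fibers have infinite image. Choose $i$ with $v_i \ne 0$, and let $f : O_{\Theta'} \to O_\Theta$ be the $i$th coordinate of $\phi$ on units. Thus $f(o+q) = f(o) + v_i$.

Let $p \in \Theta$, and choose $l$ with $p^l \nmid v_i$. The reduction of $f$ modulo $p^l$ has a period $q'$ whose prime factors lie in $\Theta'$. Since $f(o + qq') = f(o) + q'v_i$, we get $p^l \mid q'v_i$. Hence $p \mid q'$, and $p \in \Theta'$.
\end{proof}

\section{Algebras of type I}
\label{section type I}

Finally we show that the hypothesis on $A$ is necessary.

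\begin{Proposition} \label{prop type I}
Let $\Sigma$ be a twist over an ample groupoid $G$, and suppose that $B = C_r^*(G,\Sigma)$ is type I.
\begin{enumerate}
\item If $G$ is principal then $G$ is AF.
\item If $B$ is AF then no isotropy group of $G$ is infinite cyclic.
\end{enumerate}
\end{Proposition}

\begin{proof}
We first note that no open subgroupoid $G'$ has an infinite compact invariant set $F$ on which it is minimal and principal. For otherwise $C_r^*(G'|_F,\Sigma)$ would be simple, unital and infinite dimensional, and so not type I. But it is a quotient of the subalgebra $C_r^*(G',\Sigma)$ of $B$.

(1) If $G$ is not AF then, by Lemma \ref{lem finite orbits}, for some compact open $C$ the points with infinite $\langle C \rangle$-orbit form a nonempty compact invariant set. A minimal closed invariant subset of it contradicts the first paragraph.

(2) Suppose that some orbit is not discrete. Carry out the construction in the proof of Lemma \ref{lem Glimm} with $d_n = 2$, omitting the groupoids $R_n$ and $R'$ and asking only that the points $x_j$ be distinct. This gives towers in $G$ satisfying (i) and (ii) of that lemma. Their union is an open subgroupoid whose restriction to the invariant set $\Xi$ is tail equivalence, again a contradiction. So every $x \in G^{(0)}$ is isolated in the closure $F$ of its orbit. Then $C_r^*(G_x^x,\Sigma)$ is a corner in the quotient $C_r^*(G|_F,\Sigma)$ of $B$, and hence is AF. If $G_x^x \cong \IZ$ this corner is $C(\IT)$, which is not AF.
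\end{proof}

\begin{Theorem} \label{thm dichotomy}
For an AF algebra $A$ the following are equivalent.
\begin{enumerate}
\item $A$ is not type I.
\item $A$ has a Cartan subalgebra with totally disconnected spectrum whose Weyl groupoid has an infinite cyclic isotropy group.
\item $A$ has a diagonal with totally disconnected spectrum that is not conjugate to the standard diagonal.
\item $A$ has exactly continuum many conjugacy classes of diagonals with totally disconnected spectrum.
\end{enumerate}
\end{Theorem}

\begin{proof}
Condition (1) implies (2) by Corollary \ref{cor isotropy}. It implies (4) by Theorem \ref{thm many}, since a separable $C^*$-algebra has at most continuum many $C^*$-subalgebras. Clearly (4) implies (3). If $A$ is type I then (2) fails by Proposition \ref{prop type I}(2). Moreover, by Proposition \ref{prop type I}(1), a diagonal with totally disconnected spectrum has an AF Weyl groupoid. The twist is then trivial and the groupoid is the standard one, so (3) fails.
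\end{proof}

\begin{Remark}
In condition (2) one cannot replace infinite cyclic isotropy by nontrivial isotropy. The involution $k \mapsto 1 - k$ of the one point compactification of $\IZ$ has a single fixed point. Its crossed product is the algebra of convergent sequences of $2 \times 2$ matrices with diagonal limit, which is AF and type I. We have not determined which type I AF algebras have models with finite isotropy of this kind.
\end{Remark}

\end{document}
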